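\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Pe}{\mathbb P}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\nb}{\nabla}
\newcommand{\sig}{\sigma}
\newcommand{\Lm}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\U}{\mathbf U}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\Rey}{\mathrm{Re}}
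\newcommand{\We}{\mathrm{We}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\allowdisplaybreaks

\begin{document}
\title[Blow-up from smooth data for the Oldroyd model]{Finite time blow-up from $C^\infty$ data for the unforced Oldroyd model with slip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the global regularity problem for the viscous incompressible Oldroyd system with slip parameter $0<|\alpha|<1$. For all Reynolds and Weissenberg numbers and every coupling parameter, we construct $C^\infty$ initial data on $\R^2$ and on $\mathbb T^d$, $d\ge2$, whose solution blows up in finite time. There is no force and no boundary, the conformation tensor is positive definite, and the energy is arbitrarily small.
\end{abstract}
\maketitle

\section{Introduction}
\noindent We are concerned with incompressible viscoelastic fluids of Oldroyd type \cite{Ol}. In dimensionless variables their motion obeys
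\begin{equation}\label{OB}
\begin{cases}
\Rey\,(u_t+u\cdot\nb u)-(1-\omega)\Delta u+\nb\Pi=\dv\tau,\qquad \dv u=0,\\
\We\,\big(\tau_t+u\cdot\nb\tau+\tau\Omega-\Omega\tau-\alpha(D\tau+\tau D)\big)+\tau=2\omega D.
\end{cases}
\end{equation}
Here $u$ is the velocity, $\Pi$ the pressure and $\tau$ the symmetric elastic stress, while $D$ and $\Omega$ are the symmetric and skew parts of $\nb u$. The constants satisfy $\Rey,\We>0$, $\omega\in(0,1)$ and $\alpha\in[-1,1]$. The values $\alpha=1,0,-1$ give the upper convected, corotational and lower convected models. For the other values, \eqref{OB} is also called the Johnson--Segalman model \cite{JS}.

Let us recall which data are physical. For $\alpha\neq0$ the conformation tensor $\mathsf C=I+\alpha\We\,\tau/\omega$ should be positive definite. The flow preserves this property, and the energy
\[
\frac{\Rey}2\int|u|^2+\frac{\omega}{2\alpha^2\We}\int\tr(\mathsf C-I-\log\mathsf C)
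\]
is then nonincreasing. In dimension two, the substitution $\tau\mapsto\tau-(\tr\tau)I$ changes $\alpha$ into $-\alpha$ and $\mathsf C$ into its adjugate, so we may take $\alpha=a>0$. Put $\sig=\sig_*\mathsf C$ with $\sig_*=\omega/(a(1-\omega))$. After rescaling space and time, \eqref{OB} becomes
\begin{equation}\label{sys}
D_tu-\Delta u+\nb\Pi=\dv\sig,\qquad \dv u=0,\qquad D_t\sig=\cC(\nb u,\sig)-\sig+\sig_*I,
\end{equation}
where $D_t=\partial_t+u\cdot\nb$ and
\[
\cC(A,\sig)=A^a\sig+\sig(A^a)^\top,\qquad A^a=\tfrac{1+a}2A-\tfrac{1-a}2A^\top .
\]

The known results on \eqref{OB} are of two kinds.

\noindent{\bf (I) Small data, or additional structure.} Local strong solutions and small global ones go back to Guillop\'e and Saut \cite{GS}. Critical spaces were treated by Chemin and Masmoudi \cite{CM}, and for all $\omega$ by Zi, Fang and Zhang \cite{ZFZ}. Fang and Zi \cite{FZ} allowed one component of the velocity to be large. Shear flows are global \cite{GS2}. So are planar flows of related models with stress diffusion \cite{CK,BMR}.

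\noindent{\bf (II) General large data.} Lions and Masmoudi \cite{LM} found global weak solutions for $\alpha=0$. For smooth solutions there are continuation criteria \cite{CM,LMZ,Pe}. As far as we know, whether smooth solutions of finite energy can break down has been open for every $\alpha$, already in the plane.

For inviscid equations, on the other hand, C\'ordoba and Mart\'inez-Zoroa \cite{CMZ1,CMZ2} produced forced singularities by letting each of a sequence of layers amplify a finer one. Recent preprints carry this out with smooth data and no force, for the Euler equations \cite{OAI,ABC} and for the porous media equation \cite{Dai,Zh}. We borrow their general plan of passing through exact solutions whose data converge in $C^\infty$. Their amplification mechanisms do not apply here, since viscosity dominates inertia at small scales.

The aim of this paper is to show that smooth solutions of \eqref{OB} do break down when $0<|\alpha|<1$. We start from the idea of \cite{FZ}: the velocity feels the stress only through $\Pe\dv\tau$, and the divergence free condition permits one component of the solution to be large. There this gives global existence. We use it to store a large stress in a slow flow. Let $(v,w)$ be a perturbation of a solution $(\bar u,\bar\sig)$, concentrated in a thin material layer with tangent $\bt$ and normal $\bn$. To leading order $\Pe\dv w$ involves only $w_{\bt\bn}=\bt\cdot w\bn$, and $\nb v\approx-w_{\bt\bn}\,\bt\otimes\bn$, however large $w_{\bn\bn}$ may be. Along particles, $w$ should therefore follow the \emph{layer equation}
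\begin{equation}\label{layer}
W'=\cN(W):=\cC(\bar A-W_{\bt\bn}\,\bt\otimes\bn,\ \bar\sig+W)-\cC(\bar A,\bar\sig)-W,\qquad \bar A=\nb\bar u .
\end{equation}
This is the inertialess shear system of Malkus, Nohel and Plohr \cite{MNP}, placed in a moving background. A stored stress $\Lm\,b\otimes b$, $|b|=1$, amplifies finer layers at rates up to $\mu_*\Lm$, where
\[
\mu_*=(1-a)/2 .
\]
This is the viscous form of a classical short wave instability \cite{JoS}.

To obtain smooth data, the stored stress must amplify a seed which is smaller than any power of its wavelength. The proof has three main ingredients.
\begin{itemize}
\item One layer raises the stress by a bounded factor only, and its surroundings destabilize before so small a seed has grown. We use four nested layers. Two of them start and stop a long shear in the third, and this shear strengthens the fourth by a factor as large as we wish.
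\item Errors can grow faster than the layers. As in Grenier's method \cite{Gr} we arrange for them to be of higher order, here quadratic, and we only use layers of rate greater than $\mu_*\Lm/2$. A Lyapunov functional shows that errors grow at a rate close to $\mu_*\Lm$, provided the stored stress is small in $\BMO$ relative to $\Lm$.
\item The fourth layer is itself very unstable. We show that its unstable modes are not excited, by combining tangential regularity with the divergence free condition.
\end{itemize}

The data and the solutions belong to the following classes.
\begin{defn}
We set $\mathcal W=\bigcap_{j\ge0}W^{j,1}$, which is contained in $H^\infty=\bigcap_{j\ge0}H^j$. A solution is called smooth if $(u,\tau)$ is continuous in time with values in $H^\infty$.
\end{defn}

Our result is the following.
\begin{thm}\label{main}
Let $0<|\alpha|<1$, $\omega\in(0,1)$ and $\Rey,\We>0$, and let the domain be $\R^2$ or $\mathbb T^d$, $d\ge2$. For every $\eps>0$ there are data $(u_0,\tau_0)\in\mathcal W$ with
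\[
\dv u_0=0,\qquad I+\frac{\alpha\We}{\omega}\tau_0\ge\frac12I,\qquad \|u_0\|_{L^2}+\|\tau_0\|_{L^1}\le\eps,
\]
such that the smooth solution of \eqref{OB} has lifespan $T^\star\le\eps$, and
\[
\int_0^{T^\star}\|\nb u(t)\|_{L^\infty}\,dt=\infty .
\]
\end{thm}

\begin{rem}
The three values $\alpha=0,\pm1$ are not covered. For $|\alpha|=1$ we have $\mu_*=0$, and for $\alpha=0$ stretching does not multiply the stress. For $d\ge3$ our solutions depend on two variables only, and we make no claim about $\R^3$.
\end{rem}

Section 2 collects the tools. In Section 3 we prove the estimates which justify \eqref{layer}. Section 4 constructs the four layers, and Section 5 proves Theorem \ref{main}.

\head{Notation.}
\begin{enumerate}
\item Until the last paragraph of the proof we study \eqref{sys}, with $0<a<1$, on $\R^2$ or on a two-dimensional torus.
\item $(\nb u)_{ij}=\partial_ju_i$, and $\dv$ acts on rows. $\Pe$ is the Leray projector, $\mathsf J$ the rotation by $\pi/2$, $\nb^\perp=\mathsf J\nb$, and $\|\cdot\|_p$ the $L^p$ norm.
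\item $C$ and $c$ are positive constants depending only on $a$, $\sig_*$ and the domain. Constants $C_*$ may also depend on the number of derivatives taken and on the parameters $M,k,\chi$ below, but never on the large parameter $N$.
\item $A\preceq B$ means $A\le C_*N^CB$. It is essential that this exponent does not depend on $M$, $k$ or $\chi$.
\end{enumerate}

\section{The Functional Tool Box}
\noindent We use the standard local theory (see \cite{GS,CM}). Data $(u_0,\sig_0-\sig_*I)\in H^\infty$ with $\dv u_0=0$ generate a unique maximal smooth solution. If its lifespan $T^\star$ is finite, then $\int_0^{T^\star}\|\nb u\|_\infty=\infty$. If $T<T^\star$, all nearby data in $H^\infty$ have solutions on $[0,T]$, and these depend continuously on the data. The last two facts follow from the $H^j$ energy estimate, whose growth rate is $C_*(1+\|\nb u\|_\infty+\|\sig\|_\infty^2)$, and from its version for differences.

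Let $Z_1,Z_2$ be constant vector fields in orthogonal directions. We write $Z^j$ for their products of order $j$, and $Z^{\le j}$ for those of order at most $j$. The Gagliardo--Nirenberg inequalities
\begin{equation}\label{GN}
\|Z^{j_1}g\cdots Z^{j_n}g\|_2\le C_*\|g\|_\infty^{n-1}\|Z^{j_1+\dots+j_n}g\|_2,\qquad
\|Z^ig\|_p\le C_*\|g\|_p^{1-i/j}\|Z^jg\|_p^{i/j}
\end{equation}
hold for vector valued $g$ and $p=2,\infty$, uniformly in the lengths of $Z_1,Z_2$. Taking $j\ge2Mi$ in the second one gives the next lemma.

\begin{lem}\label{interp}
Let $B,M\ge1$ and $p\in\{2,\infty\}$. Suppose that $\|Z^jg\|_p\le C_*B^{M+j}$ for all $j$, and that $\|g\|_p\le\gamma$ with $\gamma\ge B^{-M}$. Then $\|Z^ig\|_p\le C_*B^{i+1}\gamma$ for all $i$.
\end{lem}

We also need the div-curl lemma.
\begin{lem}[\cite{CLMS}]\label{divcurl}
If $\dv\mathbf g=0$ and $q$ is bounded, then $|\int q\,\mathbf g\cdot\nb\psi|\le C\|q\|_{\BMO}\|\mathbf g\|_2\|\nb\psi\|_2$.
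\end{lem}

The following is a variant of the anisotropic inequality of T. Zhang on which \cite{FZ} relies.
\begin{lem}\label{aniso}
If $\partial_1g_1+\partial_2g_2=0$ and $Z_1=\ell\partial_1$ with $\ell\le1$, then $\|g_2\|_\infty\le C\ell^{-1}\|Z_1^{\le2}(g_1,g_2)\|_2$.
\end{lem}
\begin{proof}
The one-dimensional Sobolev inequalities, used after a fixed cutoff, give
\[
\|g_2\|_\infty^2\le C\ell^{-1}\|Z_1^{\le1}g_2\|_2\big(\|Z_1^{\le1}g_2\|_2+\|Z_1^{\le1}\partial_2g_2\|_2\big).
\]
Now substitute $\partial_2g_2=-\ell^{-1}Z_1g_1$.
\end{proof}

Finally we choose the profile of the layers.
\begin{lem}\label{profile}
For $\beta\in(0,1)$ and $p\in\mathbb N$ there is $\chi\in C_c^\infty(\R)$ with $-\beta\le\chi\le1=\chi(0)$ and $\|\chi\|_{\BMO}\le\beta$, whose moments of order at most $p+1$ vanish.
\end{lem}
\begin{proof}
Let $\eta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Then $g(x)=\eta(\beta'\log|x|)$ has $\BMO$ norm $O(\beta')$. Take $\varrho\in C_c^\infty$ with integral $1$ and vanishing moments of orders $1,\dots,p+1$, and put $\varrho_R=R^{-1}\varrho(\cdot/R)$. The required moments of $g-\varrho_R*g$ vanish, and $\|\varrho_R*g\|_\infty\to0$ as $R\to\infty$. For $\beta'$ small and $R$ large, translate a maximum point to $0$ and normalize.
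\end{proof}

\section{{\em A Priori} Estimates}
\noindent All solutions in this section are smooth on $[0,T]$, with $T\le1$. We define the pressure $\Pi$ and its conjugate $\Pi^*$ as the second order Riesz transforms of $\sig-\sig_*I-u\otimes u$ for which
\begin{equation}\label{press}
\dv(\sig-u\otimes u-\Pi I-\Pi^*\mathsf J)=0 .
\end{equation}
We set $A=\nb u$ and
\[
m(t)=1+\sup_{t'\le t}\big(\|(A,\sig,\Pi)(t')\|_\infty+\|u(t')\|_\infty^2\big).
\]
A \emph{labelling} is a flow $X(t,y)$ of $u$ such that $X(0,\cdot)$ is an area preserving diffeomorphism with $X(0,y)-y\in H^\infty$. Functions of $(t,x)$ are also viewed as functions of $(t,y)$ through $x=X(t,y)$. The operators $\nb$ and $\dv$ refer to $x$, and $Z_1,Z_2$ are constant fields in $y$. We put
\[
F=\nb_yX,\qquad \U=(F-I,\ u,\ A,\ \sig-\sig_*I,\ \Pi,\ \Pi^*).
\]

We begin with a rough energy inequality.
\begin{lem}\label{energy}
Suppose that $D_tV-\Delta V+\nb P=\dv H+g_1$ and that, pointwise,
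\begin{gather*}
|H|+|\dv V|\le C(m|E|+|S|+g),\\
|D_tE|+m^{-1}|D_tS|\le C(|\nb V|+m|E|+|S|+g).
\end{gather*}
Then $\cE=\|\Pe V\|_2^2+m\|E\|_2^2+m^{-1}\|S\|_2^2$ satisfies
\[
\cE'+\tfrac14\|\nb V\|_2^2\le(Cm+m'/m)\cE+C\big(\|g\|_2^2+\|g_1\|_{H^{-1}}^2\big).
\]
\end{lem}
\begin{proof}
Test the equation with $\Pe V$. We have $\|\nb V\|_2^2=\|\nb\Pe V\|_2^2+\|\dv V\|_2^2$, and the convection term is at most $\sqrt m\|\nb V\|_2\|\Pe V\|_2$. Add the transport estimates for $E$ and $S$, and use Young's inequality.
\end{proof}

In the next estimate the loss caused by $\int m$ is paid only once, whatever the number of derivatives. It is a quantitative form of the propagation of striated regularity \cite{Ch}.
\begin{prop}\label{high}
Let $B\ge2$, $M\ge1$, and let $Z_1,Z_2$ have lengths in $[B^{-M},1]$. Assume that $\|Z^{\le1}\U\|_\infty\le B$ on $[0,T]$, that $\int_0^Tm\le M\log B$, and that
\[
\|Z^j(F-I,u,\sig-\sig_*I)(0)\|_2\le C_*B^{M+j}\quad\text{for all }j.
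\]
Then $\|Z^j\U(t)\|_2\le C_*B^{C(M+j)}$ for all $j$ and all $t\le T$.
\end{prop}
\begin{proof}
We have $D_tF=\nb_yu$, $A=\nb_yu\,\adj F$ and $\dv H=\dv_y(H\adj F^\top)$, and $\adj$ is linear. So in the variable $y$ all the equations are polynomial. For $j\ge1$ apply $Z^j$ to them, and put
\[
V=Z^ju,\qquad E=(Z^jF)F^{-1},\qquad S=Z^j\sig,\qquad P=Z^j\Pi .
\]
Products with at least two differentiated factors are bounded in $L^2$ by $C_*B^C\|Z^{\le j-1}\U\|_2$, by \eqref{GN} applied to $Z\U$. Modulo such products, $Z^jA=\nb V+A\adj E$ is trace free, and
\begin{gather*}
D_tV+\nb P=\dv\big(Z^jA+S+(A+\sig-\Pi I)\adj E^\top\big),\\
D_tE=\nb V-EA,\qquad D_tS=\cC(Z^jA,\sig)+\cC(A,S)-S .
\end{gather*}
Thus Lemma \ref{energy} applies, with a constant $C$ independent of $j$. Since $\nb_yu=AF$, the norm $\|Z^ju\|_2$ obeys the same bound as the products. Differentiating \eqref{press} in the same way gives
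\begin{equation}\label{Zp}
\|Z^j(\Pi,\Pi^*)\|_2\le C_*B^C\big(\|(E,S)\|_2+\|Z^{\le j-1}\U\|_2\big).
\end{equation}
Let $\|g\|_\flat^2=\int_0^T\exp(-C\int_0^tm)\|g\|_2^2\,dt$, with the constant of Lemma \ref{energy}. Gronwall's inequality yields
\[
\|Z^j\U\|_\flat\le C_*B^C\big(B^{M+j}+\|Z^{\le j-1}\U\|_\flat\big).
\]
For $j=0$, Lemma \ref{energy} with $(V,E,S)=(u,0,\sig-\sig_*I)$ and the equation $D_tF=AF$ give $\|\U\|_\flat\le C_*B^{CM}$. By induction the asserted bound holds in $L^2(0,T;L^2)$. Finally, $D_t(F,u,A,\sig)$ is a polynomial in $\partial_y^{\le2}\U$, and each $\partial_y$ costs at most $B^MZ$. This gives the bound at each time for these four fields, and \eqref{Zp} gives it for the pressures.
\end{proof}

\begin{defn}
A solution has \emph{size} $(N,M)$ if $(u_0,\sig_0-\sig_*I)$ has $L^2$ norm at most $N$ and Fourier support in the ball of radius $N$, and
\[
\sup_{t\le T}\|(u,A,\sig,\Pi,\Pi^*)\|_{W^{1,\infty}}\le N,\qquad \int_0^T\|A\|_\infty\le\log N,\qquad \int_0^Tm\le M\log N .
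\]
\end{defn}

\begin{rem}\label{bg}
For such a solution apply Proposition \ref{high} with $X(0)=\mathrm{id}$, $Z=\partial_y$ and $B=N^C$, and then Lemma \ref{interp}. The spatial derivatives of $\U$ of order $j$ are bounded by $C_*N^{C(M+j)}$ in $L^2$, and by $C_*N^{C(j+1)}$ in $L^\infty$. By the chain rule this holds in $x$ as well as in $y$, and also for the labelling which is the identity at any given time. The $L^\infty$ bound extends to the space-time derivatives of $u,\sig,F$, by the equations and the boundedness of $\Pe\dv$ from $W^{j+2,\infty}$ to $W^{j,\infty}$.
\end{rem}

Next we consider the system linearized at $(u,\sig)$:
\begin{equation}\label{lin}
\begin{cases}
D_tv+v\cdot\nb u-\Delta v+\nb\pi-\dv w=g_1,\qquad\dv v=0,\\
D_tw+v\cdot\nb\sig-\cC(A,w)-\cC(\nb v,\sig)+w=g_2 .
\end{cases}
\end{equation}

\begin{prop}\label{sharp}
Let $(u,\sig)$ have size $(N,M)$, $N\ge2$. Let $|b|=1$, $\Lm\le N$, $0<\delta\le c$, and let $q$ be constant along particles, with $0\le q\le\Lm$. Suppose that on $[t_0,t_1]\subset[0,T]$
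\begin{equation}\label{stored}
1+\|u\|_\infty^2+\|A\|_\infty+\|\sig-q\,b\otimes b\|_\infty+\|\sig\|_{\BMO}\le\delta\Lm .
\end{equation}
Put $\gamma=(\mu_*+C\sqrt\delta)\Lm$ on $[t_0,t_1]$ and $\gamma=Cm$ elsewhere. Then the solutions of \eqref{lin} satisfy
\[
\|(v,w)(t)\|_2\le N^Ce^{\int_0^t\gamma}\|(v,w)(0)\|_2+N^C\sup_{t'\le t}e^{\int_{t'}^t\gamma}\big(\|g_1(t')\|_{H^{-1}}+\|g_2(t')\|_2\big).
\]
\end{prop}
\begin{proof}
We remove $v\cdot\nb\sig$ by passing to Alinhac's good unknowns \cite{Al}. Solve $D_t\zeta=A\zeta+v$ with $\zeta(0)=0$. Then $\dv\zeta=0$ and $[D_t,\zeta\cdot\nb]=v\cdot\nb$. The fields $V=v+A\zeta$, $E=\nb\zeta$ and $S=w+\zeta\cdot\nb\sig$ satisfy
\begin{gather*}
D_tV-\Delta V+\nb P=\dv\big(S-AE-(A+\sig-\Pi I)E^\top\big)+g_1,\qquad \dv V=\tr(AE),\\
D_tE=\nb V-EA,\qquad D_tS=\cC(\nb V-AE,\sig)+\cC(A,S)-S+g_2 .
\end{gather*}
Since $D_t\zeta=\Pe V+(1-\Pe)A\zeta$, we have $\|\zeta(t)\|_2\le N\int_0^t\|\Pe V\|_2$. Also $v=\Pe V-\Pe A\zeta$. So it is enough to estimate $\Pe V$ and $S$. Outside $[t_0,t_1]$ we use Lemma \ref{energy}.

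On $[t_0,t_1]$ take $b$ as the first basis vector. Put $\psi=\Pe V$, $G=\nb\psi$ and $\tilde S=S-q\,\cC(E,b\otimes b)$. By \eqref{stored},
\begin{gather*}
\|\nb V-G\|_2+\|D_tE-G\|_2\le C\delta\Lm\|E\|_2,\\
\|D_t\tilde S\|_2\le C\delta\Lm\big(\|G\|_2+\Lm\|E\|_2+\|\tilde S\|_2\big)+\|g_2\|_2 .
\end{gather*}
Since $E$ and $G$ are trace free, a direct computation gives
\begin{align*}
\cC(E,b\otimes b):G={}&aE_{11}G_{11}+\tfrac{1+a}2E_{21}G_{21}-\mu_*E_{12}G_{12}\\
&+\tfrac{1+a}2\,\partial_1\zeta\cdot\nb\psi_1-\tfrac{1-a}2\,\partial_2\zeta\cdot\nb\psi_2 .
\end{align*}
Moreover $(HE^\top):G=\sum H_{ij}\,\partial_j\zeta\cdot\nb\psi_i$ for any matrix $H$. Both $q$ and $A+\sig-\Pi I$ have $\BMO$ norm at most $C\delta\Lm$. By Lemma \ref{divcurl}, all these div-curl terms contribute at most $C\delta\Lm\|E\|_2\|G\|_2$ when the first equation is tested with $\psi$. Consider
\[
\tilde\cE=\|\psi\|_2^2+\int q\big(aE_{11}^2+\tfrac{1+a}2E_{21}^2\big)+\mu_*\Lm\|E\|_2^2+(\delta\Lm)^{-1}\|\tilde S\|_2^2 .
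\]
The terms $E_{11}G_{11}$ and $E_{21}G_{21}$ cancel in its derivative, and Young's inequality gives
\begin{align*}
\tfrac12\tilde\cE'\le{}&-(1-C\sqrt\delta)\|G\|_2^2+2\mu_*\Lm\|E\|_2\|G\|_2\\
&+C\sqrt\delta\,\Lm\tilde\cE+N^C\big(\|g_1\|_{H^{-1}}^2+\|g_2\|_2^2\big).
\end{align*}
The first line is at most $(1+C\sqrt\delta)\mu_*^2\Lm^2\|E\|_2^2\le(\mu_*+C\sqrt\delta)\Lm\tilde\cE$. Passing between $\cE$ and $\tilde\cE$ at $t_0$ and $t_1$ costs $N^C$, and the result follows.
\end{proof}

We can now justify \eqref{layer}. Let $(\bar u,\bar\sig)$ have size $(N,M)$, and let $\bar X$ be the labelling which is the identity at some time $t_0$. Choose direct orthonormal coordinates $(y_1,y_2)$, with any origin and any first axis. Put $\bar Y=\partial_{y_1}\bar X$, $\bt=\bar Y/|\bar Y|$ and $\bn=\mathsf J\bt$. Let $\cN(t,y,W)$ be the right side of \eqref{layer} along the particle $\bar X(t,y)$. Given a symmetric matrix $W_0$, let $W(t,\theta)$ solve
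\[
W'=\cN(t,0,W),\qquad W(0,\theta)=\theta W_0,\qquad|\theta|\le1 .
\]
We assume that, for some nondecreasing $z:[0,T]\to[N^{-M},1]$, the following hold.
\begin{itemize}
\item[(H1)] The solutions of \eqref{lin}, linearized at $(\bar u,\bar\sig)$, satisfy
\[
\sup_t\frac{\|(v,w)\|_2}{z^2}\le N\frac{\|(v,w)(0)\|_2}{z(0)^2}+N\sup_t\frac{\|g_1\|_{H^{-1}}+\|g_2\|_2}{z^2}.
\]
\item[(H2)] $|W(t,\theta)|\le Nz(t)$. The propagators from $t'$ to $t\ge t'$ generated by $\partial_W\cN(t,0,W(t,\theta))$, for all $\theta$, and by $\partial_W\cN(t,y,0)$, for all $y$, have norm at most $Nz(t)/z(t')$.
\item[(H3)] $\int_0^T\sup_\theta|W_{\bt\bn}|\,dt\le\log N$ and $\int_0^T\sup_{\theta,\,t'\le t}|W(t',\theta)|\,dt\le M\log N$.
\end{itemize}

\begin{prop}\label{insert}
There are a constant $K$, depending only on $a,\sig_*$ and the domain, and numbers $p(M)$, $M'(M)$, with the following property. Assume {\rm(H1)--(H3)}. Let $\chi$ be given by Lemma \ref{profile} with $p\ge p(M)$, and let $N$ be large in terms of $M,\beta,\chi$. Put
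\[
\ell=N^{-K},\qquad f(y)=\chi(y_1/\ell)\,\chi(y_2/\ell^7).
\]
Then there is a solution $(u,\sig,\Pi)=(\bar u+v,\bar\sig+w,\bar\Pi+\pi)$ on $[0,T]$, of size $(N^{15K},M')$, such that
\begin{equation}\label{seed}
\|(v,w)(0)\|_{W^{j,1}}\le C_*N^{15K(j+1)}z(0)\quad\text{for all }j.
\end{equation}
Let $X$ be its labelling with $X(0)=\bar X(0)$. At $x=X(t,y)$, with $W=W(t,f(y))$ and with the frame of $y=0$,
\begin{equation}\label{approx}
N|X-\bar X|+|v|+|w-W|+|\nb v+W_{\bt\bn}\bt\otimes\bn|+|\pi-W_{\bn\bn}|\le N^{-1}.
\end{equation}
On $\supp f$ the fields $\bar A,\bar\sig$ are within $N^{-1}$ of their values at $\bar X(t,0)$. Finally,
\begin{equation}\label{bmo}
\|f\circ X(t)^{-1}\|_{\BMO}\le C\beta .
\end{equation}
\end{prop}

\begin{proof}
Let $Z_1=\ell\partial_{y_1}$ and $Z_2=\ell^7\partial_{y_2}$. None of the finitely many exponents $C$ below depends on $K$, and we fix $K$ much larger than all of them. Thus $N^C\ell^{1/2}$ is always a negative power of $N$. Note that $|\supp f|\le C_*\ell^8$.

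\head{The linear wave.} We use a progressing wave expansion \cite{Lu}. In this step $y=\bar X(t)^{-1}(x)$, and $\bar D_t$ is the material derivative of $\bar u$. Let $\chi_j$ be the $j$-th primitive of $\chi$ vanishing near $-\infty$, and $\chi_{-1}=\chi'$. These functions have compact support for $j\le p+2$. The functions $f_j=\ell^{7j}\chi_j(y_2/\ell^7)$ satisfy $\bar D_tf_j=0$ and $\nb f_j=f_{j-1}|\bar Y|\bn$. With $p=p(M)$, insert
\[
v_L=\nb^\perp\sum_{j=0}^p\psi_jf_{j+2},\qquad w_L=\sum_{j=0}^pw_jf_j,\qquad \pi_L=\sum_{j=0}^p\pi_jf_j
\]
into \eqref{lin}. Cancelling the coefficient of $f_{j-1}$ in the first equation, and that of $f_j$ in the second, leads to
\[
|\bar Y|^2\psi_j\bt+\pi_j\bn-w_j\bn=\mathcal R_j,\qquad \bar D_tw_j-\partial_W\cN(t,y,0)w_j=\mathcal R_j' .
\]
The right sides are linear in the coefficients of index $j-i$, $i\ge1$, each differentiated at most $i$ times. We solve recursively, with $w_0(0)=\chi(y_1/\ell)W_0$ and $w_j(0)=0$ for $j\ge1$. By (H2) and Remark \ref{bg}, induction on $j$ and on the number $i$ of derivatives gives
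\[
|\partial_{t,y}^i(\psi_j,w_j,\pi_j)|\le C_*N^{C(1+i+j)}\ell^{-i-j}z .
\]
Hence, on a support of measure at most $C_*\ell^8$,
\begin{equation}\label{wkb}
|v_L|+|\nb v_L|+|\bar D_tv_L|+|w_L|\preceq z,
\end{equation}
and the residuals in \eqref{lin} are $\preceq\ell^{-7}(N^C\ell^6)^pz$. We fix $p(M)$ so that they are at most $\ell^4z^2$.

Each derivative of $(v_L,w_L)(0)$ costs $N^C\ell^{-7}$. So a smooth Fourier cutoff $\mathsf S$ at frequency $\ell^{-14}$ changes these data by less than any power of $N$, in every $H^j$. Let $(u,\sig)$ be the solution with data
\[
(\bar u,\bar\sig)(0)+\lambda\,\mathsf S(v_L,w_L)(0),\qquad0\le\lambda\le1 .
\]
Then \eqref{seed} holds. We want to reach $\lambda=1$.

\head{The bootstrap.} Put $Y=\partial_{y_1}X$, $\tilde\bt=Y/|Y|$, $\tilde\bn=\mathsf J\tilde\bt$ and $\pi^*=\Pi^*-\bar\Pi^*$. From now on $x=X(t,y)$. The quantities which should be small are
\[
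\cG=\big(v,\ \ \nb v+w_{\tilde\bt\tilde\bn}\,\tilde\bt\otimes\tilde\bn,\ \ \pi-w_{\tilde\bn\tilde\bn},\ \ \pi^*+w_{\tilde\bt\tilde\bn}\big).
\]
Consider the set of $\lambda$ for which the solution exists on $[0,T]$ and
\begin{equation}\label{boot}
\|Z^{\le1}\cG(t)\|_\infty\le\ell^{3/2}z(t)\quad\text{for }t\le T .
\end{equation}
It contains $0$. We shall deduce from \eqref{boot} bounds in every $H^j$, uniform in $\lambda$, together with the better estimate $\|Z^{\le1}\cG\|_\infty\preceq\ell^2z$. By the local theory the set is then closed and open, so it contains $1$.

\head{Estimates along particles.} We have $D_tX=\bar u(X)+v$ and $D_tY=(\bar A(X)+\cG_2)Y$, where $\cG_2$ is the second entry of $\cG$. Since $\int\|\bar A\|_\infty\le\log N$, it follows that
\begin{equation}\label{XY}
|Z^{\le1}(X-\bar X)|+|Z^{\le1}(Y-\bar Y)|\preceq\ell^{3/2}z .
\end{equation}
Subtracting the two stress equations now gives $D_tw=\cN(t,y,w)+\mathcal R$, with
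\[
|\mathcal R|\preceq\ell^{3/2}z(1+|w|)^2,\qquad|Z\mathcal R|\preceq\ell^{3/2}z(1+|w|)^2(1+|Zw|).
\]
On $\supp f$, the coefficients of $\cN(t,y,\cdot)$ and $\cN(t,0,\cdot)$ differ by $\preceq\ell$. Thus, for every $y$, the difference $\tilde w=w-W(t,\lambda f(y))$ solves one of the linear equations of (H2), with negligible initial value and with a source $\preceq\ell z+\ell|\tilde w|+|\tilde w|^2$. Duhamel's formula and continuity in time give
\begin{equation}\label{wW}
|w-W(t,\lambda f(y))|\preceq\ell z .
\end{equation}
The field $Zw$ solves the same linear equation, with a source $\preceq z+\ell|Zw|$ and an initial value $\preceq z(0)$. So $|Zw|\preceq z$, and by \eqref{boot}
\[
|Z^{\le1}(v,\nb v,w,\pi,\pi^*)|\preceq z .
\]
By (H3), $\int\|\nb u\|_\infty\le3\log N$ and $\int m\le CM\log N$. The equation $D_tF=AF$ then gives
\begin{equation}\label{loc}
\|Z^{\le1}\U\|_\infty\preceq1,\qquad|w|+|\nb v|+|F-\bar F|\preceq z\,(1_{\supp f}+\ell).
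\end{equation}

\head{Estimates of high order.} Each $Z$ costs $N^C$ on the initial data. So Proposition \ref{high} applies with $B=N^C$, and
\begin{equation}\label{rough}
\|Z^j\U\|_{L^2\cap L^\infty}\le C_*N^{M_1+Cj}\quad\text{for all }j,
\end{equation}
where $M_1$ depends only on $M$ and $K$. This gives the uniform $H^j$ bounds. By Lemma \ref{interp}, $\|Z^jF\|_\infty\le C_*N^{C(j+1)}$. By Remark \ref{bg} and the chain rule, \eqref{rough} therefore holds also for the background fields evaluated at $X$, and for $\cG$. So Lemma \ref{interp} can be applied to all the quantities below.

\head{The $L^2$ estimate.} Let
\[
\mathcal Y=\sup_{t\le T}z^{-1}\|(v,\nb v,w,\pi,\pi^*)\|_2 .
\]
The exact equations for the difference are
\begin{gather*}
D_tv+v\cdot\nb\bar u=\dv(\nb v+w-\pi I),\\
D_tw+v\cdot\nb\bar\sig=\cC(\bar A,w)+\cC(\nb v,\bar\sig+w)-w .
\end{gather*}
Put $\Phi=X\circ\bar X^{-1}$, $\nb\Phi=I+E$ and $g^\sharp=g\circ\Phi$. Then
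\[
(D_tg)^\sharp=\bar D_tg^\sharp,\quad\nb g^\sharp=(\nb g)^\sharp(I+E),\quad(\dv H)^\sharp=\dv\big(H^\sharp(I+\adj E^\top)\big).
\]
Hence $(v^\sharp,w^\sharp)$ solves the two evolution equations of \eqref{lin} up to errors. Each error is a term, or in the first equation the divergence of a term, of size
\[
\preceq\big(|E|+|\Phi-\mathrm{id}|+|w^\sharp|\big)\,|(v,\nb v,w,\pi)^\sharp| .
\]
By \eqref{XY}, \eqref{loc} and the bound on $|\supp f|$, such terms are $\preceq z^2(\ell^4+\ell\mathcal Y)$ in $L^2$. Also
\[
\dv v^\sharp=\tr\big((\nb v)^\sharp E\big)=-\dv\big((\adj E)v^\sharp\big),
\]
so $(1-\Pe)v^\sharp$ obeys the same bound in $H^1$. Its time derivative is a gradient and goes into the pressure. We may therefore apply (H1) to $(\Pe v^\sharp-\lambda v_L,\ w^\sharp-\lambda w_L)$. With \eqref{wkb} this gives
\[
\|(v,w)\|_2\preceq z(\ell^4+\ell\mathcal Y).
\]
The same bound holds for $\pi,\pi^*$ by \eqref{press}. It holds for $\|v\|_{H^{1-\eta}}$, for any fixed $\eta>0$, because
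\[
v_t-\Delta v=\Pe\dv(w-u\otimes v-v\otimes\bar u).
\]
By \eqref{rough}, $\|v\|_{H^2}\le C_*N^{M_2}$ with $M_2=M_2(M,K)$. Interpolating, with $\eta$ small in terms of $M$ and $K$, we get the bound for $\|\nb v\|_2$ at the cost of one more factor $N$. Thus $\mathcal Y\preceq\ell^4+\ell\mathcal Y$. Together with the $L^\infty$ bounds, this gives
\begin{equation}\label{L2}
\mathcal Y\preceq\ell^4,\qquad\|(v,\nb v,w)\|_4+\|v\|_\infty\preceq\ell^2z .
\end{equation}

\head{Use of the divergence free condition.} Let $\mathbf g$ be one of the fields $\nb^\perp v_i$, or a row of
\[
w-u\otimes v-v\otimes\bar u-\pi I-\pi^*\mathsf J .
\]
Then $\dv\mathbf g=0$. So $F^{-1}\mathbf g$ is divergence free in $y$, and its second component is $|Y|\,\mathbf g\cdot\tilde\bn$. By \eqref{L2} and Lemma \ref{interp}, $\|Z^{\le2}(F^{-1}\mathbf g)\|_2\preceq\ell^4z$. Lemma \ref{aniso} gives $|\mathbf g\cdot\tilde\bn|\preceq\ell^3z$. Since $\tr\nb v=0$, we conclude that
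\begin{equation}\label{good}
|\nb v+(\curl v)\,\tilde\bt\otimes\tilde\bn|+|\pi-w_{\tilde\bn\tilde\bn}|+|\pi^*+w_{\tilde\bt\tilde\bn}|\preceq\ell^2z .
\end{equation}

\head{The coupling of $v$ with $\Pe\dv w$.} It remains to identify $\curl v$. We use the effective velocity $v^e=v-(1-\Delta)^{-1}\Pe\dv w$, an analogue of Hoff's effective flux \cite{Ho}. It solves
\[
(\partial_t+1-\Delta)v^e=v-\Pe(u\cdot\nb v+v\cdot\nb\bar u)-(1-\Delta)^{-1}\Pe\dv\Big(D_tw-\sum_i\partial_i(u_iw)\Big).
\]
By \eqref{L2} the right side is $\preceq\ell^2z$ in $L^4$. The first equation of \eqref{lin} for $(v_L,w_L)$ and \eqref{wkb} give $\|(1-\Delta)v^e(0)\|_4\preceq\ell^2z(0)$. Since $\|\nb e^{t\Delta}\|_{L^4\to L^\infty}\le Ct^{-3/4}$, we get $\|\nb v^e\|_\infty\preceq\ell^2z$. With $\mathcal K=\Delta^{-1}\curl\dv$, \eqref{press} yields
\[
\curl v+\pi^*=\curl v^e+(1-\Delta)^{-1}\mathcal Kw-\mathcal K(u\otimes v+v\otimes\bar u).
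\]
The last two terms are $\preceq\ell^2z$ in $W^{1,4}\subset L^\infty$. With \eqref{good} this proves $\|\cG\|_\infty\preceq\ell^2z$, and Lemma \ref{interp} gives $\|Z\cG\|_\infty\preceq\ell^2z$. The bootstrap is closed.

\head{Conclusion.} Take $\lambda=1$. Then \eqref{approx} follows from \eqref{boot}--\eqref{wW}. The size follows from \eqref{loc} and the line before it, and the assertion on $\bar A,\bar\sig$ from Remark \ref{bg}.

To prove \eqref{bmo}, let $\mathcal B$ be the disc of radius $\ell^{3/4}$ about $X(t,0)$. The support of $f\circ X^{-1}$ lies within distance $\preceq\ell$ of its centre. A disc which meets this support and is not contained in $\mathcal B$ has area at least $c\ell^{3/2}$, so the mean of $|f|$ on it is negligible. On $\mathcal B$, by \eqref{XY}, the function $y_1$ is affine in $x$ up to an error $\preceq\ell^{3/2}$. Also $\nb y_2=\mathsf JY$ is constant there up to a relative error $\preceq\ell^{3/4}$. A function whose gradient is nearly constant on a disc sends the normalized area to a measure on an interval $I$, with density at most $C/|I|$. So both factors of $f$ have mean oscillation at most $C\beta$ on the discs contained in $\mathcal B$, and so does their product.
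\end{proof}

\section{Nested Layers}
\noindent This section concerns only ordinary differential equations. We measure $A$ and $\sig$ in units of a large number $\Lm$, and time in units of $\Lm^{-1}$. The new time is called $r$.

A \emph{history} is a pair $(A,\sig)(r)$ with $\tr A=0$ which solves the stress equation along one particle. A \emph{line} is the direction $\bt$ of a nonzero solution of $Y'=AY$. Given a parent history $(\bar A,\bar\sig)$, a line, and a solution $W$ of \eqref{layer}, the pair
\[
(A,\sig)=(\bar A-W_{\bt\bn}\bt\otimes\bn,\ \bar\sig+W)
\]
is again a history, with the same line. We call it a \emph{layer}. Put $\nu=\sqrt{1-a^2}$ and
\begin{gather*}
h=\frac{(1+a)\sig_{\bn\bn}+(1-a)\sig_{\bt\bt}}{2\nu},\qquad\xi=\frac{(1+a)\sig_{\bn\bn}-(1-a)\sig_{\bt\bt}}{2\nu},\qquad s=\sig_{\bt\bn},\\
e=\bar A_{\bn\bn},\qquad\Sigma=(\bar A+\bar A^\top+\bar\sig)_{\bt\bn},\qquad\Gamma=(A+A^\top)_{\bt\bn}=\Sigma-s .
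\end{gather*}
The frame rotates at the rate $\bar A_{\bn\bt}$. Up to relaxation terms of size $O(\Lm^{-1}(1+|\sig|))$, the layer equation reads
\begin{equation}\label{hxs}
h'=2ae\xi,\qquad\xi'=2aeh-\nu\Gamma s,\qquad s'=\nu\Gamma\xi .
\end{equation}
The parent is one solution, denoted by bars. The system is invariant under $(s,\Sigma)\mapsto(-s,-\Sigma)$.

A layer with $\xi>0$ comes to rest together with its parent. We then say that it is \emph{locked}.
\begin{lem}\label{lock}
For $c_0>0$ there are $\eps_0,c',C'>0$ with the following property. Let $\Lm^{-1}\le\rho\le\eps\le\eps_0$ and $\rho(R'-R)\le\eps$. Suppose that
\[
|\bar\sig|\le1/c_0,\qquad|\bar A|\le\eps e^{-c_0(r-R)}+\rho\qquad\text{on }[R,R'],
\]
and that $\xi\ge c_0(1+|\sig|)$ and $|s-\bar s|\le\eps$ at $r=R$. Then on $[R,R']$ we have $\xi\ge\frac{c_0}2(1+|\sig|)$ and
\[
|A|\le C'\big(\eps e^{-c'(r-R)}+\rho\big),\qquad|\sig(r)-\sig(R)|\le C'\eps|\sig(R)| .
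\]
\end{lem}
\begin{proof}
By \eqref{hxs},
\begin{equation}\label{damp}
(s-\bar s)'=-\nu\xi(s-\bar s)+O\big((1+|\sig|)(|\bar A|+\rho)\big).
\end{equation}
As long as $\xi\ge\frac{c_0}2(1+|\sig|)$, comparison gives the stated bound for $s-\bar s$, hence for $A$. Then $\int|A|\le C'\eps$, which gives the bound for $\sig$. For small $\eps$ this improves the lower bound on $\xi$.
\end{proof}

In the rest of this section $\Lm=\infty$, and Lemma \ref{lock} is used with $\rho=0$ and $R'=\infty$. Now $\det\sig$ is conserved, and we consider only stresses $\sig=\mathbf p\otimes\mathbf p$. Then $(\xi,s)=h(\cos\phi,\sin\phi)$, and
\begin{equation}\label{hphi}
h'=2aeh\cos\phi,\qquad\phi'=\nu(\Sigma-h\sin\phi)-2ae\sin\phi .
\end{equation}
In particular layers exist for all time.

At a rest state $(0,\mathbf p\otimes\mathbf p)$, the linear part of \eqref{layer} is the map $\cM W=-W_{\bt\bn}\,\cC(\bt\otimes\bn,\bar\sig)$. It has rank one, and its trace is
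\begin{equation}\label{rate}
\mu=-\nu\bar\xi=|\mathbf p|^2(\mu_*-\sin^2\vartheta)=\tfrac12|\mathbf p|^2(\cos2\vartheta-a),
\end{equation}
where $\vartheta$ is the angle from $\mathbf p$ to $\bt$. We call the line unstable, critical or stable according as $\mu>0$, $\mu=0$ or $\mu<0$. The critical angle $\vartheta_*\in(0,\pi/4)$ satisfies $\tan\vartheta_*=(1-a)/\nu$.

If $\mu>0$, let $W_*$ be the eigenvector for $\mu$ with $(W_*)_{\bt\bn}=1$. Over a parent close to the rest state, $\tilde W=e^{-\mu r}W$ solves
\begin{equation}\label{duh}
\tilde W'=(\cM-\mu)\tilde W+\mathcal B(r)\tilde W+e^{\mu r}\mathcal B_2(r)(\tilde W,\tilde W).
\end{equation}
Here $\mathcal B$ is the deviation of the coefficients from the rest state, and $\mathcal B_2$ is a bounded bilinear map. The semigroup $e^{r(\cM-\mu)}$ is bounded for $r\ge0$ and converges to a projection onto $W_*$.

Suppose that the parent and the line tend exponentially to this rest state as $r\to-\infty$. By contraction in Duhamel's formula, for each $\lambda\in\R$ there is a unique layer with $\tilde W\to\lambda W_*$ as $r\to-\infty$. It depends continuously on $\lambda$ and on the coefficients. We call $\mu$ its \emph{rate} and $\lambda$ its \emph{amplitude}.

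\begin{prop}\label{model}
There are $C_0,c_0>0$, depending only on $a$, with the following property. Let $(A^0,\sig^0)=(0,b\otimes b)$ with $|b|=1$, and let $\kappa>0$. There are histories $(A^i,\sig^i)$, $1\le i\le4$, each a layer over the preceding one, with rates $\mu_i\ge\mu_*/2+c_0$ and amplitudes $\lambda_i$, such that the following holds. Let $\sig^i(r,\theta)$, $|\theta|\le1$, be the stress obtained when $\lambda_i$ alone is replaced by $\theta\lambda_i$. For every $\eps>0$ and all large $R$:
\begin{itemize}
\item[(i)] for $i\le3$, we have $|\sig^i(r,\theta)|\le C_0$, $\xi^i(R)\ge c_0$ and $|A^i(R)|\le\eps$;
\item[(ii)] $\tr\sig^4(R,1)\ge\kappa$, and $|\sig^4(r,\theta)|\le C_0(1+|\sig^4(R,\theta)|)$ for $r\le R$;
\item[(iii)] if $|\sig^4(R,\theta)|>C_0$, then this layer has $\xi\ge h/2$ and $|s-\bar s|\le\eps$ at $r=R$.
\end{itemize}
\end{prop}

\begin{proof}
{\em Step 1: tumbles.} Over a rest state with $\bar\phi=\pi-\phi_0$, $0<\phi_0<\pi/2$, the system \eqref{hphi} has the solution with constant $h$ and
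\begin{equation}\label{tumble}
\tan\big(\tfrac\phi2-\tfrac\pi4\big)=-\tan\big(\tfrac\pi4-\tfrac{\phi_0}2\big)\tanh\big(\tfrac12\nu hr\cos\phi_0\big).
\end{equation}
We call it a \emph{tumble}. The phase decreases from $\pi-\phi_0$ to $\phi_0$, and $A=\Gamma\,\bt\otimes\bn$ with $\Gamma=\phi'/\nu<0$. In the frame $(\bt,\bn)$, let $\psi\in(0,\pi/2)$ be the polar angle of $\mathbf p$, and $\varphi$ that of another line. With $\vartheta=\varphi-\psi$ we have
\begin{gather*}
\tan\psi=\tan\vartheta_*\cot(\phi/2),\qquad(\cot\varphi)'=\Gamma,\\
\vartheta'=\tfrac12\Gamma\big[(\cos2\vartheta-a)\cos2\psi-\sin2\vartheta\sin2\psi\big].
\end{gather*}
Use $-\phi$, which runs over a compact interval, as the variable. At each zero of $\cos2\vartheta-a$, including the endpoints, this function has a negative derivative. So a line which ends unstable or critical began unstable, and a line which begins critical ends stable.

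\smallskip
{\em Step 2: the first layer.} It will be a tumble. Let line $2$ and line $3$ be the lines which end at $\vartheta=\vartheta_*/2$ and $\vartheta=\vartheta_*$. Both begin unstable. As $\phi_0\to0$, the initial and final values of $\psi$ tend to $0$ and $\pi/2$, and $\int\Gamma\to-\pi/\nu$. In this limit the initial angles of both lines satisfy
\[
\cot\vartheta\ge\frac{\pi-1+a}{\nu}>\frac{2+a}\nu,\qquad\text{hence}\qquad\sin^2\vartheta<\frac{1-a^2}{5+4a}<\frac{\mu_*}2 .
\]
By \eqref{rate}, for small $\phi_0$ the tumble and both lines have rates greater than $\mu_*/2$.

Along either line, let $\dot W$ be the derivative of the layer with respect to its amplitude at $0$. In the variables of \eqref{hphi},
\begin{equation}\label{var}
\dot h'=2ae\big(\dot h\cos\bar\phi-\dot\phi\,\bar h\sin\bar\phi\big),\qquad
\dot\phi'=-\nu\dot h\sin\bar\phi-(\nu\bar h+2ae)\dot\phi\cos\bar\phi .
\end{equation}
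The coefficients converge exponentially as $r\to\pm\infty$. Along line $2$, let $\mu_+>0$ be the final value of \eqref{rate}. By \eqref{duh}, the limit $\eta_2=\lim_{r\to\infty}e^{-\mu_+r}\dot W_{\bt\bn}$ exists. Along line $3$ the final matrix of \eqref{var} is nilpotent. So solutions grow more slowly than any exponential, and $\eta_3=\lim_{r\to\infty}\dot h$ exists.

Both $\eta_2$ and $\eta_3$ are real analytic in $\phi_0\in(0,\pi/2)$. Indeed, by \eqref{tumble} the coefficients extend holomorphically near each real $\phi_0$, with uniform exponential convergence. The Duhamel series and the two limits then converge uniformly there.

For $\phi_0$ near $\pi/2$, the angle $\psi$ stays near $\vartheta_*$, and $\varphi$ stays near $3\vartheta_*/2$ or $2\vartheta_*$. Both values lie in $(\vartheta_*,\pi/2)$. So $e=-\Gamma\sin\varphi\cos\varphi>0$, and $\sin\bar\phi$ does not vanish. By symmetry we may take $\sin\bar\phi>0$. Then \eqref{var}, written for $(\dot h,-\dot\phi)$, has positive off-diagonal entries. Our solution leaves $r=-\infty$ in the direction $(0,1)$, so both components stay positive. Each is then a supersolution of its diagonal equation, and $\eta_2\eta_3\ne0$ follows. By analyticity we can now fix a \emph{small} $\phi_0$ with $\eta_2\eta_3\neq0$.

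\smallskip
{\em Step 3: the second layer.} We take it along line $2$, with $\lambda_2=\pm e^{-\mu_+r_2}$. Here $r_2\to\infty$ is the last parameter to be chosen, and all constants below are independent of it. On $r\ge0$, apply \eqref{duh} at the final rest state of the first layer, with $r-r_2$ in place of $r$. It shows that $|W|\le Ce^{-c(r_2-r)}$ for $r\le r_2$. It also shows that $W(r_2+\cdot)$ converges locally uniformly to the layer of amplitude $\pm\eta_2$ over that rest state. We choose the sign for which this limit is a translate of a tumble. A tumble ends with $\xi>0$, so Lemma \ref{lock} applies and
\begin{equation}\label{A2}
|A^2(r)|\le C\varpi(r),\qquad\varpi(r):=e^{-c|r|}+e^{-c|r-r_2|}.
\end{equation}

\smallskip
{\em Step 4: the third layer.} We keep the initial direction of line $3$ and transport it by $A^2$. It is critical between the two tumbles, in the following sense. After using the symmetry, there is $h_0>0$ with
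\[
(\bar h,\bar\phi,e,\Sigma)=(h_0,\tfrac\pi2,0,h_0)+O(\varpi)\quad\text{on }[0,r_2].
\]
For a layer along this line, let $\mathsf d$ be the distance from $(h,\phi)$ to $(\bar h,\bar\phi)$, with $\phi$ taken modulo $2\pi$. It is bounded, since $\int|e|\le C$. For each $\gamma>0$,
\begin{equation}\label{slow}
\mathsf d(r)\le C_\gamma e^{\gamma(r-r')}\mathsf d(r'),\qquad0\le r'\le r\le r_2 .
\end{equation}
To see this, note that the linear part is nilpotent up to $O(\varpi)$, and choose a norm in which the nilpotent matrix has size at most $\gamma/2$. This proves \eqref{slow} until $\mathsf d$ reaches a small constant depending on $\gamma$. After that it follows from boundedness.

By Step 1, the line is stable after the second tumble. By Lemma \ref{lock} and continuous dependence on a bounded interval, there is $\eps_1>0$ such that $\mathsf d(r_2)\le\eps_1$ implies
\begin{equation}\label{stop}
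|A(r)|\le Ce^{-c(r-r_2)}\ \text{ for }r\ge r_2,\qquad\xi\ge c\ \text{ for large }r .
\end{equation}

Consider first the case $r_2=\infty$, in which the second layer is absent. By \eqref{slow} and dominated convergence in $\int e\cos\phi$, the layer of amplitude $\lambda$ has
\[
h(+\infty)=h_0+\lambda\eta_3+o(\lambda).
\]
Take $\lambda_3$ small, with $\lambda_3\eta_3<0$. The amplitudes $\lambda_3$ and $-\lambda_3$ give limits $h_-<h_0<h_+$. We claim that for the amplitude $-\lambda_3$,
\begin{equation}\label{plus}
\phi\to\phi_+:=\arcsin(h_0/h_+)\in(0,\pi/2).
\end{equation}
Indeed, from the time $C\log(1/|\lambda_3|)$ on, we have $\phi'=\nu(h_0-h_+\sin\phi)+O(\lambda_3^2)$, with an error which tends to zero. At that time $|\phi-\pi/2|\le|\lambda_3|^{3/4}$, by \eqref{slow}. The equilibria $\phi_+$ and $\pi-\phi_+$ are at a distance of order $|\lambda_3|^{1/2}$ from $\pi/2$. So $\phi$ lies well between them, and it converges to the stable one.

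Now let $r_2$ be large and finite. The third layer is the one of amplitude $\lambda_3$. On $[0,r_2]$ it has $h=h_-+O(\varpi)+o(1)$ as $r_2\to\infty$. Suppose that
\begin{equation}\label{phase}
\phi(r_2-R_1)\equiv\bar\phi(r_2-R_1)\pmod{2\pi}.
\end{equation}
Then \eqref{slow} gives $\mathsf d(r_2)\le Ce^{cR_1/2}(e^{-cR_1}+|\lambda_3|+o(1))$. We fix $R_1$ large, and then $\lambda_3$ small, so that this is less than $\eps_1$.

Since $h_-<h_0$, for large fixed $R_2$ we have
\[
\Gamma\ge c,\qquad\phi'\ge c\qquad\text{on }I=[R_2,r_2-R_2].
\]
Hence $(\phi-\bar\phi)(r_2-R_1)$, which is continuous in $r_2$, tends to infinity. So \eqref{phase} holds along a sequence $r_2\to\infty$, to which we restrict ourselves. The third layer then shears throughout $I$ and satisfies \eqref{stop}. Property (i) follows, because $\int|e|\le C$ for each of the first three layers, by \eqref{A2}.

\smallskip
{\em Step 5: the fourth layer.} Here we use the Orr mechanism: a shear shortens the material lines which are tilted against it. Write a solution of $Y'=A^3Y$ as $Y_2(-\iota,1)$ in the frame of the third layer. Then
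\[
Y_2'=e^3Y_2,\qquad\iota'=-2e^3\iota-\Gamma^3,
\]
where superscripts refer to the layers. Define line $4$ by $\iota(r_2-R_2)=\iota_0$, a large constant. For $R_2$ large we have $\iota\ge\iota_0/2$ on $I$, and $\iota(R_2)\to\infty$ as $r_2\to\infty$. Moreover
\[
e^4=-(\log|Y|)'=\frac{(\iota^2-1)e^3+\iota\Gamma^3}{1+\iota^2}.
\]
Thus on $I$
\begin{equation}\label{e4}
-|e^3|\le e^4\le|e^3|+C/\iota_0,\qquad|\Sigma^4-\Sigma^3|\le C/\iota_0,\qquad\int_Ie^4\to\infty .
\end{equation}
Outside $I$ we have $\int|e^4|\le\int|A^3|\le C$. In particular the negative part of $e^4$ has a bounded integral over $\R$.

Take $\lambda_4=-2\lambda_3$. As $r_2\to\infty$, line $4$ tends to line $3$ on $(-\infty,R_2]$, and $\mu_4\to\mu_3$. Two nested layers along the same line solve the same equation, and their amplitudes add. So on $(-\infty,R_2]$ the fourth layer converges to the solution in \eqref{plus}.

Fix $\phi_1\in(\phi_+,\pi/2)$, so that $h_+\sin\phi_1>h_0$. Take $R_2$, then $\iota_0$, then $r_2$ large. At $r=R_2$, the pair $(h^4,\phi^4)$ is as close as we wish to $(h_+,\phi_+)$. As long as $|\phi^4|\le\phi_1$ on $I$,
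\[
(\log h^4)'\ge2a\big(\cos\phi_1\,(e^4)_+-(e^4)_-\big),
\]
so $h^4$ stays above a number as close as we wish to $h_+$. By \eqref{hphi} and \eqref{e4}, the phase then cannot leave $[-\phi_1,\phi_1]$ on $I$. Therefore $h^4(r_2-R_2)\to\infty$. Afterwards $h^4$ changes by a bounded factor. We fix $r_2$ so large that the first part of (ii) holds.

\smallskip
{\em Step 6: the other amplitudes.} Consider the fourth layer with any $|\theta|\le1$. Since $|e^4|+|\Sigma^4|\le C$, there is a constant $h_1>h(-\infty)$ such that
\begin{equation}\label{trap}
\phi'\operatorname{sgn}(\sin\phi)\le-1\quad\text{whenever }h\ge h_1\text{ and }|\sin\phi|\ge\tfrac12 .
\end{equation}
So the condition $\cos\phi>0$ persists as long as $h\ge h_1$. If $h>h_1$ and $\cos\phi\le0$ at some time, then $\cos\phi\le0$ since the last time that $h=h_1$. On that interval $(\log h)'\le2(e^4)_-$. Hence there is a constant $h_2\ge h_1$ such that $h>h_2$ forces $\cos\phi>0$.

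While $h>h_2$ we therefore have $(\log h)'\ge-2(e^4)_-$, which gives the second part of (ii). After $r_2$, $h$ changes by a bounded factor. So if $C_0$ is large and $|\sig^4(R,\theta)|>C_0$, then $h>h_2$ on $[r_2,\infty)$. By \eqref{trap}, $\cos\phi\ge1/2$ for $r\ge r_2+2$. By \eqref{damp}, $s-\bar s\to0$, uniformly in such $\theta$. This proves (iii).
\end{proof}

\section{Proof of Theorem \ref{main}}
\noindent We return to the original units and write $L=\log N$. The constant $C_1\ge10$ below depends only on $a$, and is fixed in the proof of Proposition \ref{cycle}.

\begin{defn}
A \emph{$(k,N)$-state} is a solution of size $(N,2C_1k)$ on $[0,T]$, $T\le1$, together with a number $\Lm\in[L^3,N]$, a unit vector $b$, a function $0\le q\le\Lm$ which is constant along particles, and a marked particle. We require that $t_0:=T-kL/\Lm\ge0$ and that:
\begin{itemize}
\item[(S1)] $\int_0^{t_0}m\le L$ and $m(T)\le C_1\Lm$;
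\item[(S2)] \eqref{stored} holds on the \emph{window} $[t_0,T]$, with $\delta=1/k$;
\item[(S3)] on the window, $|\nb u|\le\Lm L^{-3}$ wherever $q\ge\Lm/k$;
\item[(S4)] at time $t_0$, the marked particle has $|\sig-\Lm\,b\otimes b|\le\Lm L^{-3}$.
\end{itemize}
\end{defn}

\begin{prop}\label{cycle}
There are constants $k_0,K_1$ and thresholds $N_*(k)$ with the following property. Let a $(k,N)$-state be given, with $k\ge k_0$ and $N\ge N_*(k)$, and let $k'\in\{k,k+1\}$. Then there is a $(k',N^{k^2})$-state with $\Lm'\ge2\Lm$, whose window lies inside the old one. The two initial data differ by at most $N^{K_1(j+1)-ck}$ in $W^{j,1}$, for $j\le k$.
\end{prop}

\begin{proof}
Apply Proposition \ref{model} with $\kappa=k^7$ and $\eps=k^{-2}$, and fix $R$. The function $Q(\theta)=\tr\sig^4(R,\theta)$ is continuous. Choose $\beta$ so small that $\|Q\circ g\|_{\BMO}\le1$ for every $g$ with $|g|\le1$ which obeys the bound in \eqref{bmo}. The values of $M$ that occur below depend only on $k$. So we can fix $\chi$, depending only on $k$, with enough vanishing moments. Below, $o(1)$ refers to $N\to\infty$ with $k$ fixed.

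Introduce the fast time $r=\Lm(t-T)+L$. The window becomes $[r_0,L]$, with $r_0=-(k-1)L$. Let $t_1$ be the time at which $r=-L$.

\head{Insertion of the four layers.} We apply Proposition \ref{insert} four times, always with the marked particle as origin. Particles of different solutions are identified by their initial positions. We claim that the solution available before the $i$-th insertion has the following properties.
\begin{itemize}
\item[(a)] It has size $(N^C,M(k))$. Up to a factor $C$, it satisfies (S1), and it satisfies (S2) and (S3) on $[t_0,t_1]$.
\item[(b)] In the units of Section 4, its history $(\bar A,\bar\sig)$ at the marked particle satisfies, on $[r_0,R]$,
\[
|\bar A-A^{i-1}|\le C_*L^{-3}+o(1)e^{cr},\qquad|\bar\sig-\sig^{i-1}|\le C_*L^{-2}+o(1)e^{cr}.
\]
\item[(c)] On $[R,L]$, $|\bar\sig|\le C$ and $|\bar A|\le C(\eps e^{-c(r-R)}+L^{-3})$.
\end{itemize}
For $i=1$ this follows from (S1)--(S4), since the marked particle has $q\ge\Lm/2$.

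Assume (a)--(c). Take the $y_1$-axis along the $i$-th line of the model at $r=r_0$. Let $z=e^{\mu_i(r+L)}$ on $[t_0,t_1]$, and extend it by constants. Then $z(T)=1$ and $z(0)=N^{-\mu_i(k-2)}$. Let $\cM$ and $W_*$ belong to the rest state $b\otimes b$ and the initial direction of this line. Choose $W_0$ so that the linearization of \eqref{layer} at zero carries it to $\Lm\lambda_ie^{\mu_ir_0}W_*$ at time $t_0$. We follow $W(t,\theta)$ through three intervals.

On $[0,t_0]$, the linear propagators and their inverses are at most $N^C$, by (a). So $|W|\preceq z(0)$. For $k_0$ large this is $o(1)$, and the quadratic term changes $W(t_0,\theta)$ only by a relative error $o(1)$.

On $[r_0,R]$ we use \eqref{duh}. By (b), the line differs from that of the model by $C_*L^{-2}+o(1)e^{cr}$. The relaxation rate is at most $L^{-3}$, and the interval has length at most $kL$. So $\mathcal B$ and $e^{\mu_ir}\mathcal B_2$ differ from those of the model by $o(1)$ in $L^1(dr)$. Gronwall's inequality gives, uniformly in $\theta$,
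\begin{equation}\label{close}
\big|\Lm^{-1}W(t,\theta)-\big(\sig^i(r,\theta)-\sig^{i-1}(r)\big)\big|\le o(1)e^{\mu_ir}.
\end{equation}
It also bounds the propagator of the linearization by $C_*e^{\mu_i(r-r')}$.

On $[R,L]$ we have $\int|e|\,dr\le C\eps$, by (c). By \eqref{hxs}, $1+h^2+\xi^2+s^2$ changes by at most a factor $2$. So the layers with $|\sig^i(R,\theta)|\le C_0$ remain bounded. The others are locked, by Proposition \ref{model}(iii) and Lemma \ref{lock}. In all cases
\[
|e|+|\Sigma|+|s|\le C,\qquad\xi\ge-C .
\]
All entries of the Jacobian of \eqref{hxs} are then bounded by $C$, except the diagonal entry $-\nu\xi$, which is bounded above by $C$. Hence the propagator is at most $Ce^{CL}\le N^C$, with an exponent independent of $\kappa$.

These estimates give (H3), and the part of (H2) which concerns $W$, with $N^C$ in place of $N$.

Next consider $\partial_W\cN(t,y,0)$ for arbitrary $y$. Outside $[t_0,t_1]$ we have $\int m\le CL$. On $[t_0,t_1]$ the matrix equals $q(y)\cM+O(\Lm/k)$. If $q(y)\le\Lm/k$ this follows from (S2). Otherwise it follows from (S2) and (S3), because the line then turns by $o(1)$. Since $0\le q\le\Lm$, the propagator is at most $C\exp((\mu_i+C/k)\Lm(t-t'))\le N^Cz(t)/z(t')$. This completes (H2). For $k_0$ large we have $2\mu_i\ge\mu_*+Ck^{-1/2}$, so Proposition \ref{sharp} gives (H1).

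We can therefore apply Proposition \ref{insert}, with $N^C$ in place of $N$. Let $i\le3$. Then $|W|\le C\Lm$ everywhere, $|W|\le1$ on $[0,t_0]$, and $|W|\le C_*\Lm N^{-c}\le\Lm L^{-3}$ on $[t_0,t_1]$. So \eqref{approx} gives (a) for $i+1$. With \eqref{close} it gives (b). With Proposition \ref{model}(i) and Lemma \ref{lock} it gives (c).

After four insertions we have a solution $(u,\sig)$ of size $(N^C,M(k))$. By \eqref{seed} its data have the asserted distance from the old ones.

\head{The new state.} Let $f$ be the profile of the last insertion, and let $\bn$ be the normal of the fourth model layer at $r=R$. Put $\kappa'=\max_yQ(f(y))\ge k^7$, and mark a particle at which the maximum is attained. A model layer as in Proposition \ref{model}(iii) has $\sig_{\bn\bn}\ge ch$, $|s|\le C$ and $\sig_{\bt\bt}=s^2/\sig_{\bn\bn}$. So \eqref{approx}, \eqref{close} and Lemma \ref{lock} give, for all $y$ and all $r\in[R,L]$,
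\begin{equation}\label{new}
\big|\sig-\Lm Q(f(y))\,\bn\otimes\bn\big|\le Ck^{-2}\kappa'\Lm,\qquad1+|u|^2+|\nb u|\le C\Lm .
\end{equation}
Let $t_0'$ be the time at which $r=\sqrt L$. Let $\Lm'$ be the largest eigenvalue of $\sig$ at the new marked particle at that time, and $b'$ a unit eigenvector for it. Then $\Lm'=\kappa'\Lm(1+O(k^{-2}))$ and $b'=\pm\bn+O(k^{-2})$. Put
\[
q'=\Lm'Q(f)/\kappa',\qquad L'=k^2L,\qquad T'=t_0'+k'L'/\Lm' .
\]
For $k_0$ and $N$ large we have $T'\le T$, $\Lm'\ge2\Lm$ and $L'^3\le\Lm'\le N^{k^2}$. Moreover
\begin{equation}\label{gain}
\Lm'L'^{-3}\ge\tfrac k2\,\Lm L^{-3}.
\end{equation}

Property (S2) follows from \eqref{new}, \eqref{bmo} and the choice of $\beta$. Where $q'\ge\Lm'/k'$ the layer is locked, so on the new window
\[
|\nb u|\le C\Lm\big(e^{-c(\sqrt L-R)}+L^{-3}\big).
\]
With \eqref{gain} this gives (S3).

Every history satisfies $(\det\sig)_t=-2\det\sig+\sig_*\tr\sig$. The histories of the fourth layer have $|\det\sig|\le C\Lm^2L^{-3}$ at $t_0$ by (S4), and hence also at $t_0'$. By \eqref{approx}, the smaller eigenvalue at the new marked particle is therefore $O(\Lm L^{-3})$. With \eqref{gain} this gives (S4).

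By \eqref{approx} and Proposition \ref{model}(ii), $m(T)\le C\Lm+C_2\Lm'$, where $C_2$ depends only on $a$ and not on $C_1$. We fix $C_1=C_2+10$. Also, by \eqref{close},
\[
\int_0^{t_0'}m\le CkL+C_*\sqrt L\le L' .
\]
This gives (S1). For $k_0$ large, the restriction of the solution to $[0,T']$ then has size $(N^{k^2},2C_1k')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\em Step 1: the first state.} We use a stress with $\Pe\dv\sig=0$. Take $\chi$ from Lemma \ref{profile}, with $\beta$ small in terms of $k_0$, and let $\chi_2$ be its compactly supported second primitive. For small $\beta'$, the function $g=\beta'^2\chi(x_1)\chi_2(x_2/\beta')$ satisfies
\[
\nb^2g=\chi(x_1)\chi(x_2/\beta')\,\mathbf e_2\otimes\mathbf e_2+O(\beta).
\]
The smaller eigenvalue of $\nb^2g$ is $O(\beta)$, and it is smooth near the origin. So there is $g_0\in C_c^\infty$, of size $O(\beta)$, such that $\nb^2g+g_0I$ is nonnegative and has rank one at the origin. Multiply this tensor by a constant $1+O(\beta)$ to obtain $\tau^\circ$ with $\tau^\circ(0)=b\otimes b$, $|b|=1$. Its $\BMO$ norm is $O(\beta)$. It is within $O(\beta)$ of $q^\circ\,b\otimes b$, where $q^\circ$ is the positive part of $\chi(x_1)\chi(x_2/\beta')$.

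Let $\mathsf S$ be a smooth Fourier cutoff to the ball of radius $N$, and let $\Lm=L^4$. Since $\dv\tau^\circ$ is a gradient,
\[
u=0,\qquad\sig=\sig_*I+\Lm e^{-t}\,\mathsf S\big[\tau^\circ(N^{1/2}\,\cdot)\big]
\]
solves \eqref{sys}. The cutoff changes the bracket by $O(C_*N^{-1/2})$ in $L^\infty$. For all large $N$ this is a $(k_0,N)$-state, with $t_0=0$, $T=k_0L^{-3}$, $q=\Lm q^\circ(N^{1/2}\,\cdot)$ and the origin marked. Also $\sig(0)\ge\frac34\sig_*I$. Both $T$ and $\|\sig(0)-\sig_*I\|_1$ tend to $0$ as $N\to\infty$.

\smallskip
{\em Step 2: iteration.} Start from this state with $N=N_0$ large, and apply Proposition \ref{cycle} repeatedly. We have $N_{n+1}=N_n^{k_n^2}$. We take $k_{n+1}=k_n+1$ if $N_{n+1}\ge N_*(k_n+1)$, and $k_{n+1}=k_n$ otherwise. Then $N_n\ge N_*(k_n)$ for all $n$, and $k_n\to\infty$.

For each $j$, the $n$-th increment of the data is at most $N_n^{-1}$ in $W^{j,1}$ once $n$ is large. For $j=3$ this holds for all $n$, if $k_0$ was taken large. So the data converge in $\mathcal W$, hence in $H^\infty$, to a limit $(u_0,\sig_0)$. For $N_0$ large, $\sig_0\ge\frac12\sig_*I$, and $\|u_0\|_2+\|\sig_0-\sig_*I\|_1$ is as small as we wish.

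\smallskip
{\em Step 3: blow-up.} The windows are nested compact intervals, so they contain a common time $T_\infty\le k_0(\log N_0)^{-3}$. By (S2) and (S4), the stress of the $n$-th solution has $L^\infty$ norm at least $\Lm_n/2$ at time $T_\infty$, and $\Lm_n\to\infty$. If the solution with data $(u_0,\sig_0)$ were smooth on $[0,T_\infty]$, continuous dependence would keep these norms bounded. Hence $T^\star\le T_\infty$, and the continuation criterion gives $\int_0^{T^\star}\|\nb u\|_\infty=\infty$.

Undoing the reduction to \eqref{sys} proves the theorem in dimension two. On $\mathbb T^d$ with $d\ge3$, extend $u$ and $\tau$ by zero components, independently of $x_3,\dots,x_d$. This gives a solution of \eqref{OB} with the same properties, and by uniqueness it is the smooth solution with these data.
\end{proof}

\end{document}
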